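\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CW}{\mathcal W}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\Hom}{\mathrm{Hom}}

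\begin{document}

\title{Enumeration of curves with $p$-rank constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a tropical correspondence theorem for curves of arbitrary genus and prescribed $p$-rank on toric surfaces, in every characteristic $p>0$. The tropical side is the refined count of Block and G\"ottsche. In the plane, the number of curves of degree $d$, genus $g$, and $p$-rank $f$ through $3d-1+f$ general points is $(p-1)(p^2-1)\cdots(p^{g-f}-1)$ times the coefficient of $(q-2+q^{-1})^{g-f}$ in the refined invariant of genus $f$. These curves are nodal. They are counted with positive intersection multiplicities, which equal one if $d\ge 2g-1$. Thus every coefficient in this expansion of a refined invariant solves an enumerative problem.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Mikhalkin's correspondence theorem \cite{Mik05} expresses the number of complex curves of given genus through points of a toric surface as a weighted number of tropical curves. Nishinou and Siebert \cite{NS06} extended it to rational curves in toric varieties of any dimension. Tyomkin \cite{Tyo17} went further in two directions. He constrained the moduli of the rational curve by prescribing cross-ratios, and he allowed positive and mixed characteristic. Curves of higher genus with moduli constraints were left as the next problem. In genus one the natural constraint is the $j$-invariant. The resulting count was found by Pandharipande \cite{Pan97}, and a tropical correspondence for it was recently given by Cela and Koyama \cite{CK26a,CK26b}.

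In characteristic $p$ there is a constraint on the moduli of a curve of any genus that has no complex counterpart. The Jacobian of a curve of genus $g$ has $p^f$ points killed by $p$, for an integer $0\le f\le g$ called the {\em $p$-rank}. The enumeration of curves of given $p$-rank begins with the Eichler--Deuring mass formula for supersingular elliptic curves. Van der Geer \cite{vdG99} computed the classes of the $p$-rank strata in the moduli space of abelian varieties. The strata in $\CM_g$ were studied by Faber--van der Geer \cite{FG04} and Achter--Pries \cite{AP08}. Cavalieri and Pries \cite{CP23} obtained mass formulae for one-parameter families of cyclic covers of the line.

Tropical geometry, in turn, has a count with no evident algebraic counterpart. Block and G\"ottsche \cite{BG16} replaced Mikhalkin's multiplicities by Laurent polynomials in a variable $q$, and Itenberg and Mikhalkin \cite{IM13} proved that the resulting {\em refined count} does not depend on the points. Much work has gone into finding its meaning. It has been related to $\chi_y$-genera of Hilbert schemes \cite{GS14,NPS18}, to signed counts of real curves \cite{Mik17}, and, by Bousseau \cite{Bou19}, to series of logarithmic Gromov--Witten invariants. These interpretations are motivic, signed, and virtual respectively.

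\subsection{The goals of the paper, the results, and the approach}
We show that the refined count is the tropical counterpart of the $p$-rank constraint. Expand the refined count of irreducible plane tropical curves of degree $d$ and genus $f$ as
$$G_{d,f}=\sum_{e\ge0}b_{d,f,e}\,z^e,\qquad z:=q-2+q^{-1}.$$

\begin{thm}\label{thm:intro}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $0\le f\le g\le\binom{d-1}{2}$. Fix $3d-1+f$ general points of $\PP^2_k$. The integral curves of degree $d$ through these points whose normalization has genus $g$ and $p$-rank $f$ form a finite non-empty set of nodal curves. Counted with their intersection multiplicities, which are positive integers, their number is
$$(p-1)(p^2-1)\cdots(p^{g-f}-1)\cdot b_{d,f,g-f}.$$
If $d\ge2g-1$ or $f=g$, then all the multiplicities equal one.
\end{thm}

The genus of the tropical curves is thus the $p$-rank of the algebraic ones, and the refined variable records the rest of the genus. For $f=g$ one gets Mikhalkin's formula for the Severi degrees of the plane, with no restriction on the characteristic.

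Theorem~\ref{thm:intro} is deduced from our main result, the {\em Correspondence} theorem (Theorem~\ref{thm:corr}). It holds on every polarized toric surface and in every positive characteristic, and it counts the algebraic curves over each individual tropical curve. On a general toric surface the curves may have cusps, and then their multiplicities are excess intersection numbers. For the plane we also prove a {\em Realization} theorem (Theorem~\ref{thm:real}), which determines the genera that occur over a given tropical curve.

The proof has three steps. First, the number of loops in the tropicalization of a curve is bounded by its $p$-rank. Inserted into Tyomkin's proof of Zariski's dimension bound \cite{Tyo13}, this remark shows that our problem has finitely many solutions, and that they tropicalize to curves of genus $f$. Second, we attach a Hodge integral to each tropical curve, using a compactified Severi variety over $\ZZ[t]$. In characteristic $p$, a localized form of van der Geer's formula identifies this integral with our count. Third, we evaluate the same integral in characteristic zero. For this we start from Bousseau's theorem and remove the contribution of contracted components by a formula of Pandharipande \cite{Pan99}. Virtual classes are used only in the third step.

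\section{Preliminaries}

\subsection{Conventions and notation}

\subsubsection{Toric geometry}
We fix dual lattices $M,N$ of rank two and a two-dimensional lattice polygon $\Delta\subset M_\RR$. The torus $T=\mathrm{Spec}\,\ZZ[M]$ and the toric surface $X\supset T$ of $\Delta$ are defined over $\ZZ$. The projective space of Laurent polynomials $\sum_{m\in\Delta\cap M}c_m\chi^m$ is denoted by $P$ and is viewed as a linear system on $X$. Let $v_1,\dotsc,v_r$ be the primitive inner normals of the sides of $\Delta$, each repeated according to the lattice length of its side. The zero-dimensional orbits of $X$ are called {\em corners}. The {\em punctures} of a curve are the points of its normalization that lie over $X\setminus T$. We also fix an integer $f\ge0$ and set
$$n:=r-1+f.$$
Whenever a genus $g\ge f$ is given, we write $e:=g-f$.

\subsubsection{Nodal curves}
Nodal curves are connected and projective. We denote by $\tau(C)$ the first Betti number of the dual graph of $C$. If $C$ is defined over a discretely valued field, then $\tau_0(C)$ is the value of $\tau$ on a semistable reduction, that is, the potential toric rank of the Jacobian. Finite extensions of valued fields are made without mention. If $C_i$ are the normalized components of $C$, then $\tau_0(C)=\tau(C)+\sum\tau_0(C_i)$. If $C\to C'$ is a finite map of smooth curves, then $\tau_0(C')\le\tau_0(C)$.

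Chow groups have rational coefficients. Specialization over a discrete valuation ring is denoted by $\spe$. It commutes with proper push-forward, Chern classes, and refined Gysin maps \cite[\S20.3]{Ful98}. The Hodge bundle of a family of nodal curves of genus $g$ is $\EE$, and $\lambda_i:=c_i(\EE)$. Suppose that the base $S$ is integral and the generic fiber is $C$. After passing to a cover of $S$, residues at the nodes give a trivial quotient of $\EE$ of rank $\tau(C)$. Hence
\begin{equation}\label{eq:vanish}
\lambda_i\cap[S]=0\quad\text{for } i>g-\tau(C).
\end{equation}

\subsubsection{Tropical curves}
A configuration $w_1,\dotsc,w_n\in N_\QQ$ is {\em tropically general} if it avoids a suitable finite union of linear hyperplanes in $N_\QQ^n$, depending only on $\Delta$, $f$, and $p$. We use two properties of such configurations.

\begin{itemize}
\item[(T)] A parameterized tropical curve with $r'$ ends, first Betti number $b$, and Newton polygon contained in $\Delta$ passes through at most $r'-1+b$ of the points $w_j$. The curves with ends $v_1,\dotsc,v_r$ and $b=f$ that pass through all the points have finitely many images, and these are simple tropical curves of genus $f$.
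\item[(G)] If the valuation is trivial on the prime field, then a point of $T^n$ with valuation $(w_1,\dotsc,w_n)$ lies in any dense open subset of $T^n$ that is defined over the prime field and was prescribed in advance.
\end{itemize}
Property (T) is \cite[Definition~4.7, Propositions~4.11 and~4.13]{Mik05}. Property (G) holds because a non-zero Laurent polynomial does not vanish at a point where its terms have distinct valuations.

A simple curve $\Gamma$ is dual to a subdivision of $\Delta$ into triangles and parallelograms. If its genus is $f$ and its ends are $v_1,\dotsc,v_r$, then it has $2f-2+r$ three-valent vertices. For such a vertex $w$, let $m_w$ be twice the area of the dual triangle. The {\em refined multiplicity} of $\Gamma$ is
\begin{equation}\label{eq:BG}
G(\Gamma):=\prod_w\frac{q^{m_w/2}-q^{-m_w/2}}{q^{1/2}-q^{-1/2}}=\sum_{e\ge0}b_e(\Gamma)z^e .
\end{equation}
The factor of $w$ is $\prod_{0<j<m_w/2}(z+4\sin^2(\pi j/m_w))$, multiplied by $(z+4)^{1/2}$ if $m_w$ is even. By Pick's formula $\sum(m_w-1)$ is even. Thus $G(\Gamma)$ is a polynomial in $z$ of degree $\frac12\sum(m_w-1)$, and all its coefficients up to this degree are positive.

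\subsection{The $p$-rank}
Consider a family of nodal curves of genus $g$ over a base $Y$ of characteristic $p$. Let $A\colon\EE\to\EE^{(p)}$ be the linearized Cartier operator. The $p$-rank $\sigma(C)$ of a fiber is the rank of a high iterate of $A$. It is lower semicontinuous, and $\sigma(C)=\tau(C)+\sum\sigma(C_i)$, where $C_i$ are the normalized components; see \cite[\S2]{AP08}. Therefore, over a discretely valued field of characteristic $p$,
\begin{equation}\label{eq:key}
\tau_0(C)\le\sigma(C).
\end{equation}
By the genus and the $p$-rank of an integral curve in $X$ we mean those of its normalization.

Let $\pi\colon\mathrm{Fl}\to Y$ be the bundle of flags $0=E_0\subset E_1\subset\dots\subset E_e\subset\EE$ with $E_i$ of rank $i$. The conditions
\begin{equation}\label{eq:flag}
A(E_i)\subset E_{i-1}^{(p)},\qquad 1\le i\le e,
\end{equation}
define the zero scheme of a section $s$ of a vector bundle with graded pieces $\Hom(E_i/E_{i-1},(\EE/E_{i-1})^{(p)})$. The image of this scheme in $Y$ is $\{\sigma\le f\}$. For a cycle class $\alpha$ on $Y$, apply the localized top Chern class of $s$ to $\pi^*\alpha$ and push forward. This gives a class $\nu_e\cap\alpha$ on $\{\sigma\le f\}$, of dimension $\dim\alpha-e$. The operation commutes with specialization. The next lemma is van der Geer's formula \cite{vdG99} in this setting.

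\begin{lem}\label{lem:class}
The image of $\nu_e\cap\alpha$ in the Chow group of $Y$ is $\kappa_e\lambda_e\cap\alpha$, where $\kappa_e:=\prod_{i=1}^e(p^i-1)$.
\end{lem}

\begin{proof}
In terms of the Chern roots $a_1,\dotsc,a_g$ of $\EE$, the push-forward of the top Chern class is the sum over $S_g/S_{g-e}$ of the translates of
$$(p-1)^e\,a_1\cdots a_e\prod_{i\le e,\ j>i}\frac{a_i-pa_j}{a_i-a_j}.$$
By \cite[III, (1.4), (2.2), (2.8)]{Mac95}, this sum is $(p-1)^e\prod_{i\le e}\frac{p^i-1}{p-1}$ times the $e$-th elementary symmetric function.
\end{proof}

Let $\Nil_e$ be the variety of $g\times g$ matrices of Cartier type whose high iterates have rank at most $f$. The pairs consisting of a matrix and a flag that satisfy \eqref{eq:flag} form a vector bundle over the flag variety. This bundle maps birationally onto $\Nil_e$, since $E_i=A^{-1}(E_{i-1}^{(p)})$ for a general pair. Hence $\Nil_e$ is irreducible of codimension $e$. By the projection formula, $\nu_e$ is locally the intersection product of the matrix of $A$ with $\Nil_e$. In particular, a proper intersection contributes the usual positive multiplicity \cite[\S8.2]{Ful98}.

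\subsection{The objectives of the paper}
Let $k$ be algebraically closed of characteristic $p$, and let $F=k(\!(t)\!)$. Fix $\bxi=(\xi_1,\dotsc,\xi_n)\in T^n(\overline F)$ such that the points $w_j:=\val(\xi_j)$ are tropically general. We compare two sets:
\begin{itemize}
\item the set $\CW$ of integral curves in $P(\overline F)$ of $p$-rank at most $f$ and of {\em arbitrary genus}, which contain all $\xi_j$ and no corners;
\item the finite set $\CW^\tr$ of simple tropical curves of genus $f$ through the points $w_j$, given by (T).
\end{itemize}
We will construct a map $\Tr\colon\CW\to\CW^\tr$ and count the curves of each genus in its fibers.

\subsection{A toy example}
For plane cubics $G_{3,0}=q+10+q^{-1}=12+z$. Theorem~\ref{thm:intro} says that a general pencil of cubics contains $12$ rational curves and $p-1$ supersingular ones. This agrees with the degree of the Hasse invariant. For quartics the values in \cite[Example~2.9]{IM13} become
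$$G_{4,0}=620+155z+19z^2+z^3,\qquad G_{4,1}=225+45z+3z^2,\qquad G_{4,2}=27+3z.$$
So $11$ general points lie on $620$ rational quartics, on $155(p-1)$ supersingular elliptic quartics, and on $19(p-1)(p^2-1)$ quartics of genus two and $p$-rank zero. The second number can be checked independently. It is the product of Pandharipande's number $3\cdot620$ of quartics with given $j$-invariant \cite{Pan97} and the weighted number $(p-1)/12$ of supersingular $j$-invariants.

\section{Tropicalization}\label{sec:trop}

Let $C$ be the normalization of an integral curve in $X$ that meets $T$, defined over a discretely valued field of any characteristic. The dual graph of a semistable reduction of the punctured curve is naturally a parameterized tropical curve; see \cite{Tyo12} or \cite[\S3]{Tyo17}. Its ends correspond to the punctures, its first Betti number is $\tau_0(C)$, and its image is the tropicalization of the curve. Suppose that the Newton polygon lies in $\Delta$, that there are $r'$ punctures, and that the curve contains $l$ points with tropically general valuations. Then (T) gives
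\begin{equation}\label{eq:ineq}
l\le r'-1+\tau_0(C).
\end{equation}

\begin{thm}[Dimension]\label{thm:dim}
Let $Z\subset P_k$ be an irreducible locally closed subset that parameterizes distinct integral curves in $T$. If the generic member has $r'$ punctures and $p$-rank $f'$, then $\dim Z\le r'-1+f'$.
\end{thm}

\begin{proof}
Set $l:=\dim Z$. The variety of members of $Z$ with $l$ points on them is irreducible of dimension $2l$, and it dominates $T^l$. Choose $l$ points in $T(F)$ with tropically general valuations, whose coordinates are algebraically independent over $k$. Over a finite extension of $F$ they lie on a curve $C$ that represents the generic point of $Z$. Now apply \eqref{eq:ineq} and \eqref{eq:key}.
\end{proof}

If one uses $\tau_0(C)\le g(C)$ in place of \eqref{eq:key}, this is the argument of \cite{Tyo13}. It gives $\dim Z\le r'-1+g$ in every characteristic, including zero.

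Let $\varphi\colon C\to X$ be a morphism from a nodal curve. We call it {\em admissible} if its image contains no corners, $\tau(C)=0$, exactly one component $C'$ is not contracted, and $\varphi|_{C'}$ is birational onto its image and transversal to the boundary. The restriction to $C'$ is then called the {\em core}.

\begin{lem}\label{lem:adm}
Let $\varphi\colon C\to X$ be a morphism from a nodal curve over a discretely valued field of any characteristic, with $\varphi_*[C]\in P$. Assume that the image contains no corners and contains points with valuations $w_1,\dotsc,w_n$. Then $\tau_0(C)\ge f$. If equality holds, then $\varphi$ is admissible and the tropicalization of its image belongs to $\CW^\tr$.
\end{lem}

\begin{proof}
Let $C_1,\dotsc,C_a$ be the normalizations of the distinct components of the image, and let $r_i$ be their numbers of punctures. No component lies in the boundary, since there are no corners. Each $C_i$ is dominated by a component of $C$, so $\tau(C)+\sum\tau_0(C_i)\le\tau_0(C)$. Also $\sum r_i\le r$, with equality only if $\varphi_*[C]$ is reduced and all $C_i\to X$ are transversal to the boundary. By \eqref{eq:ineq},
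$$r-1+f=n\le\sum_i\bigl(r_i-1+\tau_0(C_i)\bigr)\le r-a+\tau_0(C)-\tau(C).$$
So $\tau_0(C)\ge f$. Equality forces $a=1$, $\tau(C)=0$, $r_1=r$, and $\tau_0(C_1)=f$. The last assertion then follows from (T).
\end{proof}

\begin{cor}
The set $\CW$ is finite, its members have $p$-rank exactly $f$, and tropicalization defines a map $\Tr\colon\CW\to\CW^\tr$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:dim}, the integral curves of $p$-rank at most $f$ that contain no corners form a constructible set of dimension at most $n$, defined over $\FF_p$. Finiteness follows from (G). The rest follows from \eqref{eq:key} and Lemma~\ref{lem:adm}.
\end{proof}

By the same dimension count, we may assume that the $\xi_j$ are smooth points of all members of $\CW$.

\section{Correspondence}\label{sec:corr}

\subsection{The multiplicities}
Let $V_g$ be the moduli space over $\ZZ$ of the following data: a smooth curve $C$ of genus $g$, distinct points $y_1,\dotsc,y_r,x_1,\dotsc,x_n\in C$, and a morphism $\varphi\colon C\to X$ that is birational onto its image and satisfies
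$$\mathrm{div}(\varphi^*\chi^m)=\sum_i(v_i,m)y_i\quad\text{for all }m\in M.$$
The locus in $\CM_{g,r+n}$ where these divisors are principal is the preimage of the zero section in the square of the Jacobian. So it is locally given by $2g$ equations. The space $V_g$ is open in a $T$-torsor over this locus. By the remark after Theorem~\ref{thm:dim}, its fibers over $\ZZ$ have dimension at most $r-1+g+n=2n+e$, which is the expected dimension. Hence $V_g$ is a local complete intersection, flat over $\ZZ$, of relative dimension $2n+e$.

The group that permutes the points $y_i$ with equal $v_i$ acts freely on $V_g$. It also acts freely on the labelings of the ends of any $\Gamma\in\CW^\tr$. We count unlabeled curves, so we divide the fundamental and virtual classes of all labeled moduli spaces by its order.

Let $\overline V_g$ be the closure of $V_g$ in $\overline\CM_{g,r+n}\times P\times T^n$, where the last factor records the points $\varphi(x_j)$. It is flat over $\ZZ$ and proper over $T^n$. Gysin pull-back gives a class $\bxi^![\overline V_{g,\overline F}]$ of dimension $e$ on the fiber over $\bxi$.

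\begin{defin}
The {\em genus $g$ multiplicity} $m_g(C)$ of $C\in\CW$ is the degree of the part of the zero-cycle $\nu_e\cap\bxi^![\overline V_{g,\overline F}]$ that lies over $C\in P$.
\end{defin}

Proposition~\ref{prop:p} below shows that the locus supporting this cycle lies over the finite set $\CW$, so the definition makes sense. We call $C$ {\em immersed} if its normalization map is unramified.

\begin{thm}[Correspondence]\label{thm:corr}
Let $p$, $\Delta$, and $g\ge f\ge0$ be arbitrary.

(1) For every $\Gamma\in\CW^\tr$,
$$\sum_{C\in\Tr^{-1}(\Gamma)}m_g(C)=(p-1)(p^2-1)\cdots(p^{g-f}-1)\cdot b_{g-f}(\Gamma).$$

(2) Let $C\in\CW$ be immersed. If the genus of $C$ is not $g$, then $m_g(C)=0$. Otherwise $m_g(C)$ is a positive integer, namely the intersection multiplicity on $V_g$ of the conditions $\varphi(x_j)=\xi_j$ and $A\in\Nil_e$.
\end{thm}

The proof takes up the rest of the section. After extending $F$ and rescaling the valuation, we may assume that $\bxi\in T^n(F)$, that $\val(t)=1$, and that all vertices of the curves in $\CW^\tr$ are integral.

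\subsection{The Hodge integral of a tropical curve}\label{subsec:hodge}
Let $Y$ be proper over a field and carry a family of nodal curves of genus $g$. Assume that $\tau\ge f$ everywhere, and that the open set $\{\tau=f\}$ is a disjoint union of open sets $U_\Gamma$, $\Gamma\in\CW^\tr$. For an integral $S\subset Y$ of dimension $e$, set
$$\langle S\rangle_\Gamma:=\int_S\lambda_e\ \text{ if $S$ meets $U_\Gamma$},\qquad \langle S\rangle_\Gamma:=0\ \text{ otherwise},$$
and extend linearly.

\begin{lem}\label{lem:pair}
The functional $\langle\cdot\rangle_\Gamma$ respects rational equivalence. If $Y$, the family, and the sets $U_\Gamma$ are given over a discrete valuation ring, then it is preserved by specialization.
\end{lem}

\begin{proof}
Let $S'$ be an integral closed substack of any dimension. It meets at most one of the sets $U_\Gamma$. By \eqref{eq:vanish}, on cycles supported in $S'$ the functional equals $\int\lambda_e$ if $S'$ meets $U_\Gamma$, and is zero otherwise. Both assertions follow.
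\end{proof}

Let $B:=\mathbb A^1\times T^n$ over $\ZZ$, with coordinates $(t,a_1,\dotsc,a_n)$, and let $B_0:=\{t=0\}$. Map $V_g\times\mathbb G_m$ to $B$ by $a_j=t^{-w_j}\varphi(x_j)$. For every vertex $w$ of every curve in $\CW^\tr$, crossings included, map $V_g\times\mathbb G_m$ to a copy $P_w$ of $P$ by $(t^{(w,m)}c_m)_m$, where $\sum c_m\chi^m$ is the equation of the image. Define $\CY_g$ to be the closure of $V_g\times\mathbb G_m$ in
$$\overline\CM_{g,r+n}\times P\times\prod_wP_w\times B.$$
It is flat over $\ZZ$ and proper over $B$. Over $t\ne0$ it is $\overline V_g\times\mathbb G_m$.

Let $U_\Gamma$ be the set of points over $B_0$ at which $\tau=f$ and the following open condition holds: for each vertex $w$ of $\Gamma$, the coordinates in $P_w$ indexed by the vertices of the dual cell $\Delta_w$ are non-zero. Consider a point of $\CY_g$ over a discrete valuation ring in which $t$ is a non-zero non-unit, and normalize $\val(t)=1$. Its reduction satisfies this open condition if and only if, for each $w$, the minimum of $\val(c_m)+(w,m)$ is attained at all vertices of $\Delta_w$. The cells $\Delta_w$ cover $\Delta$. So this happens if and only if the polynomial has Newton polygon $\Delta$ and tropicalization $\Gamma$.

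Every point of $\CY_g$ over $B_0$ is the reduction of such a point whose generic fiber lies in $V_g\times\mathbb G_m$. By Lemma~\ref{lem:adm}, we conclude that $\tau\ge f$ over $B_0$, and that $\{\tau=f\}$ is there the disjoint union of the open sets $U_\Gamma$.

For a point $b$ of $B$ with values in a field $L$, put $\alpha_b:=b^![\CY_{g,L}]$. This is a class of dimension $e$ on the fiber over $b$. Since $\CY_g$ is flat over $\ZZ$, these classes are compatible with specialization along any point of $B$ with values in a discrete valuation ring. The scheme $B_0$ is irreducible. So by Lemma~\ref{lem:pair} the number
$$H_g(\Gamma):=\langle\alpha_b\rangle_\Gamma,\qquad b\in B_0(L),$$
depends neither on $b$ nor on the field $L$. We compute it twice.

\subsection{The computation in characteristic $p$}

\begin{prop}\label{prop:p}
Let $y$ be a geometric point of $\overline V_g$ over $\bxi$ with $\sigma\le f$. Then its image $C\in P$ belongs to $\CW$. If $C$ is immersed, then $y\in V_g$. Furthermore,
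$$\sum_{C\in\Tr^{-1}(\Gamma)}m_g(C)=\kappa_eH_g(\Gamma).$$
\end{prop}

\begin{proof}
Restrict $\CY_g$ to the $k[\![t]\!]$-point $(t,t^{-w_j}\xi_j)$ of $B$, and let $b$ be its closed point. The generic fiber is the fiber of $\overline V_g$ over $\bxi$. The reduction of $y$ has $\tau\le\sigma\le f$, so it lies in some $U_\Gamma$. Hence $C$ has tropicalization $\Gamma$ and contains no corners.

Choose a discrete valuation ring $R$ with algebraically closed residue field, and an $R$-point of $\overline V_g$ with generic point in $V_g$ and closed point $y$. We may assume that the generic map extends to a stable map $\mathcal C\to X_R$. Its special fiber $\mathcal C_0\to X$ has image cycle $C$, and $\sigma(\mathcal C_0)\le f$. This fiber is defined over a finitely generated extension of $F$, to which the valuation of $F$ extends discretely. By \eqref{eq:key} and Lemma~\ref{lem:adm} it is admissible. Its core $C'$ is the normalization of $C$ and has $p$-rank at most $f$. Thus $C\in\CW$.

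Assume that $C$ is immersed, and let $\mathcal C\to\mathcal C'\to X_R$ be the Stein factorization. The surface $\mathcal C'$ is normal and its special fiber is generically reduced, so this fiber is reduced. The map $C'\to\mathcal C'_0$ is bijective, because each maximal connected contracted subcurve meets $C'$ once. It is unramified, because $C'\to X$ is. Hence it is an isomorphism, and $\mathcal C'$ is smooth over $R$. The points $x_j$ remain distinct in $\mathcal C'_0$ since the $\xi_j$ are distinct. The points $y_i$ remain distinct by transversality. So $\mathcal C'$ is an $R$-point of $V_g$, and $y\in V_g$.

The locus $\{\sigma\le f\}$ in the fiber over $b$ is the disjoint union of its intersections with the sets $U_\Gamma$. We have seen that the points over $\Tr^{-1}(\Gamma)$ are exactly those that reduce into $U_\Gamma$. So the sum in question is the degree of the part of $\nu_e\cap\alpha_b$ in $U_\Gamma$. Write $\alpha_b$ as a combination of integral cycles $S$. If $S$ misses $U_\Gamma$, it contributes nothing. If $S$ meets $U_\Gamma$, then all of $\nu_e\cap[S]$ lies in $U_\Gamma$, and its degree is $\kappa_e\int_S\lambda_e$ by Lemma~\ref{lem:class}. The total is $\kappa_e\langle\alpha_b\rangle_\Gamma$.
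\end{proof}

\subsection{The computation in characteristic zero}
In this subsection $K=\CC(\!(t)\!)$ and $\xi_j=t^{w_j}$. We restrict the spaces $\CY_g$ to the $\CC[\![t]\!]$-point $(t,1,\dotsc,1)$ of $B$.

\subsubsection{Bousseau's theorem}
Following \cite[\S4]{Bou19}, and rescaling if necessary, choose an integral polyhedral decomposition of $N_\RR$ whose one-skeleton contains all curves of $\CW^\tr$, and in which the $w_j$ are vertices. It defines a toric degeneration of $X$. Let $\CL_g$ be the stack of stable logarithmic maps of genus $g$ to this degeneration, with contact orders $v_1,\dotsc,v_r$ and with $n$ more marked points mapped to the sections $\xi_j$. It is a proper Deligne--Mumford stack over $\CC[\![t]\!]$. Both fibers carry virtual classes of dimension $e$, and $\spe[\CL_{g,K}]^\vir=[\CL_{g,0}]^\vir$.

A point of $\CL_{g,0}$ determines a polyhedron of parameterized tropical curves through the $w_j$, all supported on its dual graph. By (T), $\tau\ge f$. If $\tau=f$, then all these curves have the same image $\Gamma\in\CW^\tr$, since $\CW^\tr$ is finite. Generization replaces the polyhedron by a face. So $\{\tau=f\}$ is a disjoint union of open sets $U_\Gamma$, and $\langle\cdot\rangle_\Gamma$ is defined on $\CL_{g,0}$.

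\begin{thm}[Bousseau]\label{thm:bousseau}
For every $\Gamma\in\CW^\tr$,
$$\sum_{g\ge f}(-1)^{g-f}\bigl\langle[\CL_{g,0}]^\vir\bigr\rangle_\Gamma\,u^{2g-2+r}=\prod_w2\sin\frac{m_wu}{2}.$$
\end{thm}

This is the form in which \cite[Theorem~1]{Bou19} is proved. The virtual class is decomposed there into terms indexed by rigid tropical curves $h$ \cite[\S4]{Bou19}. The term of $h$ is supported in $U_\Gamma\cup\{\tau>f\}$ if $h$ has $f$ loops and image $\Gamma$, and in $\{\tau>f\}$ if $h$ has more loops. So the left-hand side is the sum of the contributions of the curves $h$ over $\Gamma$. The gluing formula \cite[Proposition~13, Corollary~16]{Bou19} expresses this sum as a product over the vertices, and the factors are computed in \cite[\S8]{Bou19}.

\subsubsection{Contracted components}
Write $g=g'+h$. For an admissible map of genus $g$ whose core has genus $g'$, the Hodge bundle splits as $\EE'\oplus\EE''$. Here $\EE'$ comes from the core, and $\EE''$ has rank $h$. Define numbers $\gamma_{g',h}$ by
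$$\sum_{h\ge0}\gamma_{g',h}u^{2h}=\Bigl(\frac{\sin(u/2)}{u/2}\Bigr)^{2g'-2+r}.$$

\begin{lem}\label{lem:ghost}
(1) The locus $V^\circ\subset V_{g',\QQ}$ of unramified maps is smooth and dense.

(2) In the stack of $n$-pointed stable logarithmic maps of genus $g$ to $X_\QQ$, the admissible maps with core in $V^\circ$ form an open substack, and the core defines a morphism from it to $V^\circ$. The virtual class restricts to a class of dimension $h$ on each fiber, and the integral of $(-1)^hc_h(\EE'')$ over this class is $\gamma_{g',h}$.
\end{lem}

The fibers are not proper. The integral is nevertheless well defined, since $c_h(\EE'')$ vanishes where the contracted curves acquire loops.

\begin{proof}
(1) Forget the points $x_j$. The deformations of $\varphi\colon C'\to X$ are governed by the logarithmic normal sheaf $\CN$, the cokernel of $T_{C'}(-\sum y_i)\to N\otimes\CO_{C'}$. If $\varphi$ is unramified, then $\CN=\omega_{C'}(\sum y_i)$, so $H^1(\CN)=0$. This gives smoothness. In characteristic zero, the tangent space at a general point of a reduced component injects into $H^0(\CN/\text{torsion})$; see \cite[\S2.2]{CH98}. The bundle $\omega_{C'}(\sum y_i)$ has no base points, as $r\ge3$. So the presence of torsion would make the dimension smaller than $r-1+g'$. This gives density.

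(2) Consider the stack of stable logarithmic maps $\psi\colon C\to(C';y_1,\dotsc,y_r)$ of degree one to the fibers of the universal curve over $V^\circ$, taking $x_j$ to $x_j$. Composition with $\varphi$ identifies its geometric points of compact type with the admissible maps in question. This morphism is \'etale. Indeed, forget the $x_j$ again, and consider a small extension of a deformation of $\varphi\psi$ that factors through a deformation of $\varphi$. Extend the latter, using (1). The obstruction to extending the factorization is a section of $\psi^*\CN$. Since $H^0(C,\psi^*\CN)=H^0(C',\CN)$, a unique change of the extension of $\varphi$ removes it. So the morphism is an open immersion.

The obstruction theories of $\varphi\psi$ and of $\psi$ differ by the cohomology of $\psi^*\CN$. Its $H^0$ accounts for the deformations of $\varphi$, and its $H^1$ forms a vector bundle $\mathrm{Ob}$ of rank $h$. Therefore the virtual class on a fiber is the virtual class of the space of maps to $C'$, capped with $c_h(\mathrm{Ob})$. The divisor equation removes the points $x_j$. By \cite{AMW14} we may replace logarithmic maps by relative ones. The required number is then
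$$\int_{[\overline\CM_{g'+h}(C'/\{y_i\},\,1)]^\vir}c_h(\mathrm{Ob})\,c_h(\EE''^\vee).$$
This is the degree-one local Gromov--Witten invariant of $\CN\oplus\CO$ over $C'$, relative to the points $y_i$. It equals the absolute invariant, by the degeneration formula and because the level $(0,0)$ cap has no higher genus terms \cite[\S\S3,\,6]{BP08}. By \cite{Pan99}, the absolute invariant is the coefficient of $u^{2h}$ in $\bigl(\frac{\sin(u/2)}{u/2}\bigr)^{\deg\CN}$. Finally, $\deg\CN=2g'-2+r$.
\end{proof}

\begin{prop}\label{prop:0}
$H_g(\Gamma)=b_{g-f}(\Gamma)$ for all $g\ge f$.
\end{prop}

\begin{proof}
By (G), Lemma~\ref{lem:ghost}, and generic smoothness, we may assume the following for all $g'$. The fiber of $\overline V_{g'}$ over $\bxi$ has pure dimension $e':=g'-f$. The generic points of its components $Q$ lie in $V^\circ$, and the map to $T^n$ is smooth there. Thus $H_{g'}(\Gamma)=\sum_Q\langle\spe[Q]\rangle_\Gamma$.

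Write $[\CL_{g,K}]^\vir=\sum_ia_i[W_i]$ with $W_i$ integral of dimension $e$. Suppose that the closure of $W=W_i$ meets $U_\Gamma$. A map in $U_\Gamma$ misses the closures of the corners of $X_K$, because $\Gamma$ lies in the one-skeleton of the decomposition. So the generic map of $W$ misses the corners. It also has $\tau_0=f$ for a discrete valuation centered in $U_\Gamma$. By Lemma~\ref{lem:adm} it is admissible. Hence only those $W_i$ whose generic map is admissible can contribute to $\langle[\CL_{g,0}]^\vir\rangle_\Gamma$.

Let $W$ be any such cycle, let $g'$ be the genus of its core, and set $h:=g-g'$. Choose a normal integral scheme $\widetilde W$, proper and generically finite over the closure of $W$, with two properties. First, the core extends to a morphism $\rho\colon\widetilde W\to\CY_{g'}$. Second, every component of the generic curve, with its special points, extends to a family of stable curves. On $\widetilde W$ we then have $\EE=\EE'\oplus\EE''$ and $\tau=\tau'+\tau''$, where $\EE'$ and $\tau'$ are pulled back by $\rho$.

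Let $S$ be a component of the special fiber of $\widetilde W$. We have $\tau'\ge f$ on $S$. So \eqref{eq:vanish} gives
$$\int_S\lambda_e=\int_Sc_{e'}(\EE')\,c_h(\EE''),$$
and this number is zero unless $\tau'=f$ and $\tau''=0$ at the generic point of $S$. In the latter case $S$ meets the preimage of $U_\Gamma\subset\CL_{g,0}$ if and only if $\rho(S)$ meets $U_\Gamma\subset\CY_{g'}$. Indeed, both conditions say that the generic core has tropicalization $\Gamma$ for the valuation defined by $S$. Summing over $S$ with multiplicities, we get
$$\bigl\langle\spe[\widetilde W_K]\bigr\rangle_\Gamma=\bigl\langle\spe\,\rho_*\bigl(c_h(\EE'')\cap[\widetilde W_K]\bigr)\bigr\rangle_\Gamma .$$
The push-forward has dimension $e'$, so it is a combination of the classes $[Q]$. After dividing by the degree of $\widetilde W_K\to W$ we obtain
$$\langle\spe[W]\rangle_\Gamma=\sum_Qd_Q(W)\langle\spe[Q]\rangle_\Gamma,$$
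where $d_Q(W)$ is the integral of $c_h(\EE'')$ over the fiber of $W$ above the generic point of $Q$.

The cycles $W_i$ that meet the open substack of Lemma~\ref{lem:ghost}(2) have admissible generic maps, and together they represent the virtual class on that substack. Hence $\sum_ia_id_Q(W_i)=(-1)^h\gamma_{g',h}$ for every $Q$. Therefore
$$(-1)^{g-f}\bigl\langle[\CL_{g,0}]^\vir\bigr\rangle_\Gamma=\sum_{g'=f}^g(-1)^{g'-f}H_{g'}(\Gamma)\,\gamma_{g',g-g'}.$$
Multiply by $u^{2g-2+r}$, sum over $g$, and use Theorem~\ref{thm:bousseau}. The result is
$$\sum_{g'\ge f}(-1)^{g'-f}H_{g'}(\Gamma)\Bigl(2\sin\frac u2\Bigr)^{2g'-2+r}=\prod_w2\sin\frac{m_wu}{2}.$$
Now divide by $(2\sin\frac u2)^{2f-2+r}$ and put $q=\exp(iu)$, so that $z=-(2\sin\frac u2)^2$. There are $2f-2+r$ vertices, so by \eqref{eq:BG} the identity becomes $\sum_{g'}H_{g'}(\Gamma)z^{g'-f}=G(\Gamma)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:corr}}
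Assertion (1) follows from Propositions~\ref{prop:p} and~\ref{prop:0}. Let $C$ be immersed. By Proposition~\ref{prop:p}, all points of $\overline V_g$ over $(C,\bxi)$ with $\sigma\le f$ lie in $V_g$. If the genus of $C$ is not $g$, there are no such points. Otherwise there is exactly one, up to the labeling of the $y_i$. It is an isolated solution of conditions of total codimension $2n+e$ on a scheme of pure dimension $2n+e$. So the intersection is proper, and (2) follows. \qed

\section{Realization in the plane}

In this section $X=\PP^2$ and $P=|\CO(d)|$, so that $r=3d$ and $n=3d-1+f$. Let $Z_{d,g,f}\subset P_k$ be the locus of integral curves of genus $g$ and $p$-rank $f$.

\subsection{The curves are nodal}
For $f=g$ the next proposition is Zariski's theorem, which in positive characteristic is due to Christ, He, and Tyomkin \cite{CHT23}.

\begin{prop}\label{prop:nodal}
Every irreducible component $Z$ of $Z_{d,g,f}$ has dimension $3d-1+f$, and its general member is nodal.
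\end{prop}

\begin{proof}
The group $\mathrm{PGL}_3$ preserves $Z$. So a general member of $Z$ is transversal to the coordinate triangle and lifts to $V_g$. Near the lift, the locus $\{\sigma=f\}$ is the preimage of $\Nil_e$, and has codimension at most $e$. Hence $\dim Z\ge n$. Theorem~\ref{thm:dim} gives the opposite inequality.

Suppose that the general member is not nodal. Then it has (a) a singular branch, or (b) a point with at least three branches, or (c) two smooth tangent branches. Let $Z'\subset Z$ consist of the curves that have such a point at a fixed corner. In case (c) require also that the common tangent be a fixed side of the triangle. Since $\mathrm{PGL}_3$ is transitive on flags, $\dim Z'\ge n-2$ in cases (a) and (b), and $\dim Z'\ge n-3$ in case (c).

A branch that meets the triangle with multiplicity $\mu$ lowers the number of punctures by $\mu-1$. In case (a) there is a branch with $\mu\ge4$. In case (b) there are three branches with $\mu\ge2$. In case (c) there are two branches with $\mu\ge3$. So the members of $Z'$ have at most $3d-3$ punctures in the first two cases, and at most $3d-4$ in the third. Theorem~\ref{thm:dim} gives $\dim Z'\le n-3$ and $\dim Z'\le n-4$ respectively. This is a contradiction.
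\end{proof}

\begin{thm}[Realization]\label{thm:real}
All curves in $\CW$ are nodal. A curve $\Gamma\in\CW^\tr$ is the tropicalization of a curve of genus $g$ in $\CW$ if and only if
$$f\le g\le f+\tfrac12\sum_w(m_w-1).$$
Counted with intersection multiplicities, the number of such curves is $\kappa_{g-f}b_{g-f}(\Gamma)$. If $d\ge2g-1$ or $g=f$, then the multiplicities equal one.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:nodal}, the non-nodal integral curves of $p$-rank at most $f$ form a set of dimension less than $n$. By (G), none of them contains $\bxi$. Now apply Theorem~\ref{thm:corr} and the description of the coefficients $b_e(\Gamma)$ that follows \eqref{eq:BG}. The last assertion is Proposition~\ref{prop:one} below.
\end{proof}

\subsection{Multiplicity one}

\begin{lem}\label{lem:anumber}
Let $f<g$. At the generic point of every component of the locus of smooth curves of genus $g$ and $p$-rank $f$, the Cartier operator has rank $g-1$.
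\end{lem}

\begin{proof}
We may assume that $g\ge2$. By \cite[Corollary~3.6]{AP08}, the closure of the component contains a chain of elliptic curves $D_1,\dotsc,D_g$ in which exactly $D_1,\dotsc,D_e$ are supersingular. We show that $A$ has rank at least $g-1$ on every smooth deformation of this chain.

On the universal deformation space, let $s_l$ be the smoothing parameter of the node $D_l\cap D_{l+1}$. Over $\{s_l=0\}$ the curve has two sides, and $\EE$ splits accordingly. These splittings are compatible with each other and with $A$. By extending sections stratum by stratum from the origin, we find a basis $\omega_1,\dotsc,\omega_g$ of $\EE$ such that, over each $\{s_l=0\}$, the form $\omega_i$ is supported on the side of $D_i$. Write $A(\omega_i)=\sum_jA_{ij}\omega_j^{(p)}$. Then $A_{ij}$ is divisible by every $s_l$ whose node separates $D_i$ from $D_j$. The entry $A_{ii}$ is a unit exactly when $i>e$.

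We claim that $A_{i,i+1}/s_i$ is a unit for $i<e$. Restrict to a one-parameter family that smooths only the $i$-th node, with local equation $xy=s_i$. Near the node, $\omega_i$ is a unit times $dx=-s_i\,dy/y^2$. So $\omega_i/s_i$ restricts on $D_{i+1}$ to a form $\eta$ with one double pole. The Cartier operator takes $\eta$ to $(A_{i,i+1}/s_i)(0)\,\omega_{i+1}^{(p)}$. The forms $\eta$ and $\omega_{i+1}$ are a basis of $H^1_{\rm dR}(D_{i+1})$, on which the Cartier operator is non-zero. It kills $\omega_{i+1}$, so it does not kill $\eta$. This proves the claim.

Consider the minor obtained by deleting row $e$ and column $1$. For $l<e$ it has $l$ rows but only $l-1$ columns of index at most $l$. So each of its terms is divisible by $s_1\cdots s_{e-1}$. Suppose that the quotient of a term is a unit. Then each node $l<e$ separates the indices of exactly one factor, the other nodes separate none, and no factor $A_{ii}$ with $i\le e$ occurs. The only such term is $\prod_{i<e}A_{i,i+1}\prod_{i>e}A_{ii}$. Hence the minor is a unit times $s_1\cdots s_{e-1}$, and it does not vanish on smooth curves.
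\end{proof}

\begin{prop}\label{prop:one}
If $d\ge2g-1$ or $g=f$, then $m_g(C)=1$ for every $C\in\CW$ of genus $g$.
\end{prop}

\begin{proof}
Forget the points $x_j$. At a nodal curve the space of maps is smooth, with tangent space $H^0(\CN)$, where $\CN=\omega(\sum y_i)$. We claim that over the generic point of a component $Z$ of $Z_{d,g,f}$, the section $s$ defined by \eqref{eq:flag} vanishes transversally, and its zero scheme embeds in the space of maps.

There is nothing to prove if $g=f$. Otherwise $d\ge2g-1$, and the Euler sequence gives $H^1(\varphi^*T_{\PP^2})=0$. So the space of maps is smooth over the stack of curves of genus $g$. It therefore suffices to prove the claim on that stack, at a generic point $C$ of the $p$-rank $f$ locus. There $A$ has rank $g-1$ by Lemma~\ref{lem:anumber}, so the flag is unique: $E_i=A^{-1}(E_{i-1}^{(p)})$.

Frobenius has zero differential. So along the fiber of $\mathrm{Fl}$, the derivative of $s$ is given on graded pieces by the injections $A\colon\EE/E_i\to(\EE/E_{i-1})^{(p)}$. It is thus injective, with cokernel $\Hom(E_e,\mathrm{Coker}\,A)$. Next, $A$ extends to a surjection $H^1_{\rm dR}\to\EE^{(p)}$ that is horizontal for the Gauss--Manin connection. This surjection induces a non-zero map from $H^1(\CO_C)$ to the line $\mathrm{Coker}\,A$. By Serre duality, that map is given by a non-zero regular form $\omega^*$. The derivative of $s$ along the base, taken modulo the fiber directions, is therefore the map $H^1(T_C)\to\Hom(E_e,\mathrm{Coker}\,A)$ whose transpose is
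$$E_e\to H^0(\omega_C^{\otimes2}),\qquad\omega\mapsto\omega\,\omega^*.$$
The transpose is injective, so the derivative is surjective. The claim follows.

Thus near the generic point of $Z$, the class $\nu_e$ is represented by a smooth subscheme whose tangent space is an $n$-dimensional subspace of $H^0(\CN)$. No non-zero section in this subspace vanishes at $n$ general points of the curve. So, after restoring the points $x_j$, the map from this subscheme to $T^n$ is generically \'etale. By (G) it is \'etale over $\bxi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:intro}}
The cycle $\nu_e\cap[V_{g,\FF_p}]$ is effective, and its support has dimension $2n$. Over a dense open subset of $T^n_{\FF_p}$, its components are finite and flat and parameterize nodal curves. Over this subset the weighted count is constant. By (G) we may compute it at $\bxi$. Theorem~\ref{thm:real} gives $\kappa_e\sum_\Gamma b_e(\Gamma)=\kappa_eb_{d,f,e}$. The proof of Proposition~\ref{prop:one} gives the assertion about multiplicities. Finally, $G_{d,f}$ has degree $\binom{d-1}2-f$ by \cite[Proposition~2.11]{IM13}. So some $G(\Gamma)$ has this degree, and $b_{d,f,e}>0$ throughout the stated range. \qed

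\section{Afterword}

\subsection{Multiplicities do occur in the plane}
Let $p=2$ and $d=2l+1\ge5$. Consider the curves $xQ_1^2+yQ_2^2+Q_3^2=0$, where $Q_i\in k[x,y]$ have degree $l$. They form a linear subspace of $P$ of codimension $e=\binom{l+1}2$, whose general member is smooth. The regular forms $(H/Q_2)^2dx$ with $\deg H\le l-1$ are exact. So the kernel of $A$ has dimension at least $e$. By Theorem~\ref{thm:dim}, the general member has $p$-rank exactly $g-e$, where $g=\binom{d-1}2$. Hence the subspace is the closure of a component of $Z_{d,g,g-e}$. Along it $A$ is the direct sum of an invertible operator and a zero block of size $e\ge3$. The variety $\Nil_e$ is singular at such a matrix, so these curves have multiplicity greater than one.

\subsection{Cusps do occur on other toric surfaces}
Let $p=3$ and $f=0$, and let $\Delta$ have vertices $(1,0)$, $(0,1)$, $(-1,-1)$. Up to the torus action, the curves that contain no corners are $x+y+(xy)^{-1}=a$. For $a\ne0$ they are ordinary elliptic curves. For $a=0$ the curve is rational and cuspidal; compare \cite{Tyo13}. So $\CW$ contains no curve of genus one. On the other hand, $G(\Gamma)=3+z$ for the unique $\Gamma\in\CW^\tr$. By Theorem~\ref{thm:corr}, the cuspidal curves have total genus one multiplicity $2$. The immersion hypothesis in Theorem~\ref{thm:corr}(2) therefore cannot be dropped.

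\end{document}
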